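\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Unique continuation and Courant's theorem\\ for sublaplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that unique continuation fails for smooth sublaplacians, without any added
potential. Given a metric on a proper bracket generating subbundle, an arbitrarily
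small change of the density produces a nonzero harmonic function vanishing on one
side of a hypersurface. On a closed contact manifold, every conformal class contains
a sublaplacian having an eigenfunction with arbitrarily small support. We deduce that
Courant's nodal domain theorem is false for sublaplacians, and we find its sharp
replacement: for $k\geq 2$ a $k$-th eigenfunction has at most $2k-2$ nodal domains,
and this number is attained in every such conformal class. The proofs rely on the
approximation of a sublaplacian by its model operators on the tangent groups.
\end{abstract}

\maketitle

\section{Introduction}
This paper has two purposes. The first is to settle the unique continuation problem
for smooth sublaplacians on distributions of constant rank. The second is to find the
correct form of Courant's nodal domain theorem for these operators.

Throughout, $M$ is a connected manifold of dimension $d$, and $H\subset TM$ is a
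bracket generating subbundle. We are given a metric $g$ on $H$ and a positive density
$\mu$ on $M$. All these data are smooth, and functions are real-valued except in
Section~\ref{sec:peak}. If $\nabla f$ denotes the horizontal gradient of $f$, the
sublaplacian is
\begin{equation}
  \Delta=\Delta_{g,\mu}=-\Div_{\mu}\circ\nabla .
\end{equation}
When $H$ is equiregular and $\mu$ is Popp's density, $\Delta$ is the \emph{intrinsic}
sublaplacian of~\cite{ABGR}. The basic example is the horizontal sublaplacian
$\Delta_b$ of a strictly pseudoconvex CR manifold with a chosen contact form.

An operator $P$ has the \emph{unique continuation property} if a solution of $Pu=0$
on a connected open set is zero as soon as it vanishes on a nonempty open subset. For
$\Delta$ this holds when $H=TM$ (Aronszajn~\cite{Ar}) and when the data are real
analytic (Bony~\cite{Bo}). In the other direction, Bahouri~\cite{Ba} showed that it
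fails for $\Delta+V$, for some smooth potential $V$, when $H$ is a hyperplane bundle
whose Levi form has rank two. This is the earlier result closest to ours. It covers
the Heisenberg group $\bH^{3}$, but not the groups $\bH^{2n+1}$ with $n\geq 2$.
Moreover, it is obtained by geometrical optics, a method which produces complex
potentials, and these cannot be absorbed into the density. Positive results on
$\bH^{2n+1}$, under extra assumptions on the solution, are due to
Garofalo-Lanconelli~\cite{GL}.

To our knowledge, the problem for $\Delta$ itself has remained open. It is the reason
for the analyticity assumptions in the controllability results of
Laurent-L\'eautaud~\cite{LL}, and in the versions of Courant's theorem due to
Eswarathasan-Letrouit~\cite{EL} and Frank-Helffer~\cite{FH}.

\subsection{Failure of unique continuation}
Let $\cL:H\times H\to TM/H$ be the Levi form, $\cL(X,Y)=[X,Y]\bmod H$. For
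$r\in C^\infty(M)$ and $a\in M$ we consider the condition
\begin{equation}\label{eq:cond}
  \cL_a(\nabla r(a),\,\cdot\,)\neq 0 .
\end{equation}

\begin{theorem}\label{thm:local}
Suppose that $r(a)=0$ and that~\eqref{eq:cond} holds.\smallskip

1) There are real smooth functions $v$ and $V$ near $a$, both vanishing on
$\{r\leq 0\}$, such that $(\Delta+V)v=0$ and $a\in\supp v$.\smallskip

2) There are a positive function $h\in C^\infty(M)$ and a smooth function $u$ near
$a$ such that
\begin{equation}
  \Delta_{g,h^2\mu}\,u=0,\qquad a\in\supp u\subset\{r\geq 0\}.
\end{equation}
We can take $h-1$ arbitrarily small in $C^\infty$ and supported in any given
neighborhood of $a$.
\end{theorem}

Nothing is assumed about the corank or the step of $H$, and the rank of $\cL$ may
vary. This leads to the following characterization.

\begin{corollary}\label{cor:char}
For given $(M,H,g,\mu)$ the following are equivalent:\smallskip

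(i) $H=TM$;\smallskip

(ii) $\Delta+V$ has the unique continuation property for every real
$V\in C^\infty(M)$;\smallskip

(iii) $\Delta_{g,\mu'}$ has this property for every smooth positive density
$\mu'$.\smallskip

\noindent If $H$ is equiregular, they are also equivalent to:\smallskip

(iv) The intrinsic sublaplacian of every metric conformal to $g$ has this property.
\end{corollary}

\subsection{Eigenfunctions with small support}
Suppose that $H$ is a contact structure and $d=2n+1$. By a \emph{noncharacteristic
domain} we mean a connected, relatively compact open set $\Omega=\{r>0\}$ such that
$\{r=0\}$ is nonempty and $\nabla r$ does not vanish on it. As $\cL$ is
nondegenerate, \eqref{eq:cond} then holds all along $\partial\Omega$. Every nonempty
open set contains such domains (see Section~\ref{sec:compact}).

A positive function $h$ defines a \emph{conformal change}
\begin{equation}\label{eq:conf}
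  \hat g=h^{2/n}g,\qquad \hat\mu=h^{2+2/n}\mu,\qquad
  \hat\Delta=\Delta_{\hat g,\hat\mu}.
\end{equation}
If $\Delta$ is intrinsic, so is $\hat\Delta$. On a CR manifold~\eqref{eq:conf} is the
change of contact form $\hat\theta=h^{2/n}\theta$. On a closed manifold we write
$0=\lambda_1<\lambda_2\leq\cdots$ for the eigenvalues of a sublaplacian. The
\emph{nodal domains} of a function $u$ are the components of $\{u\neq0\}$.

\begin{theorem}\label{thm:eigen}
Let $(M,H)$ be a closed contact manifold, with any $g$ and $\mu$. Let $k\geq2$ and
let $\Omega_1,\ldots,\Omega_{k-1}$ be noncharacteristic domains with disjoint
closures. Then there is a conformal change such that:\smallskip

1) The eigenvalues of $\hat\Delta$ satisfy
$\lambda_{k-1}<\lambda_k=\cdots=\lambda_{2k-2}=1<\lambda_{2k-1}$.\smallskip

2) The space $\ker(\hat\Delta-1)$ has a basis $u_1,\ldots,u_{k-1}$ such that $u_i$ is
supported in $\overline{\Omega}_i$ and has exactly two nodal domains.
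\end{theorem}

For instance, the standard CR sphere carries contact forms for which $\Delta_b$ has
an eigenfunction supported in a given small ball. For such a contact form the heat,
wave and Schr\"odinger equations have nonzero solutions that vanish outside the ball
at all times. Hence they are not approximately controllable from its exterior, and
the analyticity assumption of~\cite{LL} cannot be dropped, even in the absence of a
potential.

\subsection{The sharp form of Courant's theorem}
Courant's theorem asserts that a $k$-th eigenfunction of a Riemannian Laplacian has
at most $k$ nodal domains. For sublaplacians this bound is established
in~\cite{EL} and~\cite{FH} when unique continuation is available. In the general
smooth case these papers give the bound $k+\operatorname{mult}(\lambda_k)-1$, and
leave open whether the multiplicity term can be removed. We show that it cannot.

\begin{theorem}\label{thm:courant}
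Let $M$ be closed and let $k\geq 2$.\smallskip

1) An eigenfunction of $\Delta$ with eigenvalue $\lambda_k$ has at most $k-1$ nodal
domains of each sign, hence at most $2k-2$ in all.\smallskip

2) If $H$ is a contact structure, then after a suitable conformal change some
eigenfunction with eigenvalue $\lambda_k$ has exactly $2k-2$ nodal domains.
\end{theorem}

Thus Courant's bound holds for $k\leq2$ and fails for every $k\geq3$. The examples
also realize equality in the bound of~\cite{EL}. The first part is the analogue of a
theorem of Alessandrini~\cite{Al} on elliptic operators with H\"older coefficients,
and its proof is short. The main point is the second part.

\subsection{Model operators and the method of proof}
We follow the point of view of Ponge~\cite{Po}, which builds on the Heisenberg
calculus of Beals-Greiner~\cite{BG} and Taylor~\cite{Ta}. There the principal part of
an operator at a point is its \emph{model operator}, an invariant operator on a
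tangent group whose law is given by the Levi form. We use this idea twice.

First, we conjugate $\Delta$ by $e^{\rho}$, where $\rho=e^{1/r}$, and we dilate by the
factor $r(p)^2$ around each point $p$. This gives a smooth family of semiclassical
problems, which reduces on $\{r=0\}$ to a problem for the model operator. The Levi
form survives in this limit, and allows us to give H\"ormander's Poisson bracket the
sign for which localized approximate solutions exist~(\cite{Ho1}, \cite{Zw}). Second,
the model operator of a parametrix determines the singularity of its kernel. We use
this to close up the solutions inside a domain and to control their signs.

Superposing approximate solutions is the classical way of producing nonuniqueness
(see~\cite{Ho3}, \cite{Ba}). The difficulty here is that a real function $v$ vanishes
on hypersurfaces, across which $\Delta v/v$ has to be smooth. We deal with it by
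taking a random superposition, which is small only on a set of small measure. An
estimate of Agmon type~\cite{Ag} then lets us move the error off that set.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the facts about sublaplacians that we need.
Theorem~\ref{thm:local} and Corollary~\ref{cor:char} are proved in
Section~\ref{sec:local}. In Section~\ref{sec:compact} we construct compactly supported
solutions on contact manifolds, and in Section~\ref{sec:nodal} we prove
Theorems~\ref{thm:eigen} and~\ref{thm:courant}. The proofs of two technical results,
Propositions~\ref{prop:peak} and~\ref{prop:solve}, occupy Sections~\ref{sec:peak}
and~\ref{sec:solve}.

\section{Sublaplacians and their model operators}\label{sec:prelim}
We fix an auxiliary Riemannian metric on $M$. It is used to define the distance
$\dist$, the $C^l$ norms and the Sobolev norms $\|\cdot\|_s$. The norm of $L^2(\mu)$
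is written $\|\cdot\|$, and integrals are taken with respect to $\mu$ unless another
measure is shown. For a potential $V$ we set
\begin{equation}
  E_V(f)=\int\big(|\nabla f|^2+Vf^2\big).
\end{equation}

\subsection{Subelliptic estimates}
The following results are classical.

\begin{proposition}[\cite{Ho2}, \cite{RS}, \cite{Bo}]\label{prop:classical}
1) For each compact $K\subset M$ there is $\epsilon>0$ such that, for all $s\geq0$
and all smooth $f$ supported in $K$,
\begin{gather}
  \|f\|_{\epsilon}\leq C(\|\nabla f\|+\|f\|),\label{eq:sub1}\\
  \|f\|_{s+\epsilon}+\|\nabla f\|_{s+\epsilon}\leq C_s(\|\Delta f\|_s+\|f\|_s).
  \label{eq:sub2}
\end{gather}

2) For smooth $V$ the operator $\Delta+V$ is hypoelliptic. If $M$ is closed and
$\Delta f$ lies in the Sobolev space $L^2_s$, then $f\in L^2_{s+\epsilon}$.\smallskip

3) A nonnegative solution of $(\Delta+V)f=0$ on $M$ is either positive or zero.
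\end{proposition}

By~\eqref{eq:sub1} and the Sobolev embedding there are $q>2$ and $C_0>0$ such that,
for $f$ supported in $K$,
\begin{equation}\label{eq:sobolev}
  \|f\|_{L^q}^2\leq C_0(\|\nabla f\|^2+\|f\|^2).
\end{equation}
Moreover, a sequence of such functions on which the right-hand side is bounded has a
subsequence converging in $L^2$. Since $H$ is bracket generating, a distribution with
$\nabla f=0$ on a connected open set is constant there. Arguing by contradiction we
get, for every open $U\Subset M$ with $\overline U\neq M$, the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
  \|f\|^2\leq C_U\|\nabla f\|^2,\qquad f\in C^\infty_c(U).
\end{equation}
If $M$ is closed, the domain of the closure of $E_V$ contains the Lipschitz functions
and embeds compactly in $L^2$. Thus $\Delta+V$ has discrete spectrum.

We shall also use the ground state identity, valid for smooth $z$ and $f$,
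\begin{equation}\label{eq:ground}
  |\nabla(zf)|^2+Vz^2f^2=z^2|\nabla f|^2+f^2z(\Delta+V)z+\Div_\mu(f^2z\nabla z).
\end{equation}

\subsection{Privileged coordinates and model operators}\label{sub:model}
For hyperplane bundles the following construction is described in~\cite{BG}
and~\cite[Sect.~2]{Po}. In higher corank we give weight two to the whole of $TM/H$.

In a chart, let $X_1,\ldots,X_d$ be a frame of $TM$ such that $X_1,\ldots,X_m$ is an
orthonormal frame of $H$. Then $\Delta=-\sum_{j\leq m}X_j^2+\sum_{j\leq m}b_jX_j$ with
smooth $b_j$. For a point $p$ let $\psi_p$ be the affine coordinates centered at $p$ in
which $X_j(p)=\partial_j$ for all $j$. Write $y=(y',y'')\in\R^m\times\R^{d-m}$ and,
for $t>0$, set
\begin{equation}
  \kappa_{p,t}(y)=\psi_p^{-1}(ty',t^2y''),\qquad Y_j=t\,\kappa_{p,t}^*X_j,
  \quad 1\leq j\leq m.
\end{equation}
If $(\psi_p)_*X_j=\sum_k a_{jk}(p,y)\partial_k$, then $a_{jk}(p,0)=\delta_{jk}$ and
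\begin{equation}
  Y_j=\sum_{k\leq m}a_{jk}(p,ty',t^2y'')\partial_k
  +\sum_{k>m}t^{-1}a_{jk}(p,ty',t^2y'')\partial_k .
\end{equation}
These coefficients are smooth in $(p,t,y)$ up to $t=0$. As
$[Y_j,Y_k]=t^2\kappa_{p,t}^*[X_j,X_k]$, we obtain:

\begin{lemma}\label{lem:model}
1) The fields $Y_j$ and the operator
\begin{equation}
  t^2\kappa_{p,t}^*\Delta=-\sum Y_j^2+t\sum(b_j\circ\kappa_{p,t})Y_j
\end{equation}
depend smoothly on $(p,t)$ up to $t=0$, and $Y_j(0)=\partial_j$.\smallskip

2) At $t=0$ the field $Y_j-\partial_j$ involves only derivatives in $y''$, and
$[Y_j,Y_k](0)=\cL_p(X_j,X_k)$, where the frame identifies $T_pM/H_p$ with the
$y''$-space.
\end{lemma}

The operator $\Delta^p=-\sum Y_j^2$ obtained at $t=0$ is the model operator of
$\Delta$ at $p$.

\subsection{Parametrices on a contact manifold}
Kernels are taken with respect to $\mu$, and $\mu$ is used to regard measures as
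generalized functions.

\begin{lemma}\label{lem:parametrix}
Let $H$ be a contact structure and let $V\in C^\infty(M)$. There are operators $Q$
and $\cR$ such that $(\Delta+V)Q=1-\cR$, whose kernels are real and supported in any
given neighborhood of the diagonal. The kernel of $\cR$ is smooth. The kernel $k_Q$ of
$Q$ is smooth off the diagonal and, for $x\neq y$ in a compact set, it satisfies
\begin{equation}\label{eq:kernel}
  k_Q(x,y)\geq c\,\dist(x,y)^{-1}-C,\qquad c>0.
\end{equation}
Furthermore, $Q$ maps $C^\infty_c(M)$ to $C^\infty(M)$.
\end{lemma}

\begin{proof}
As the Levi form does not vanish, $\Delta+V$ has a parametrix $Q$ of order $-2$ in the
Heisenberg calculus (\cite{BG}, \cite[Sect.~7.1]{Po}). By~\cite[Sects.~3.4, 4]{Po},
up to a smooth positive factor and a smooth remainder, its kernel is
$K(x,-\varepsilon_x(y))$. Here $\varepsilon_x$ denotes the Heisenberg coordinates at
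$x$, and $K\sim\sum_{j\geq-2n}K_j$, where $K_j(x,\cdot)$ is homogeneous of degree $j$
(up to logarithms when $j\geq0$). Moreover, $K_{-2n}(x,\cdot)$ is the convolution
kernel of the model operator $Q^x$, and $Q^x$ inverts $\Delta^x$.

It follows that $K_{-2n}(x,\cdot)$ is the unique homogeneous fundamental solution of
$\Delta^x$. This is the time integral of the heat kernel~\cite{Fo}, so it is
nonnegative, and it is positive off the origin by the strong maximum principle.
Therefore, near the diagonal, $\Re k_Q(x,y)\geq c|\varepsilon_x(y)|_H^{-2n}$, where
$|\cdot|_H$ is a homogeneous norm. Since $|\varepsilon_x(y)|_H\leq C\dist(x,y)^{1/2}$
and $n\geq1$, it remains to take the real part of the kernel and to cut it off near
the diagonal.
\end{proof}

\section{Real solutions vanishing on one side of a hypersurface}\label{sec:local}
In this section $U\Subset M$ is open and $r\in C^\infty(M)$ satisfies~\eqref{eq:cond}
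at every point of $\overline U\cap\{r=0\}$. We set
\begin{equation}
  \Omega=U\cap\{r>0\},\qquad \rho=e^{1/r}\quad\text{on }\{r>0\}.
\end{equation}

\begin{definition}
Let $\Omega'\subset\Omega$ be open. The space $\cT(\Omega')$ (resp.~$\cS(\Omega')$)
consists of the $f\in C^\infty(\Omega')$ such that, for every differential operator
$D$ on $M$, the function $\rho^NDf$ is bounded on $\Omega'$ for some (resp.~every)
$N\in\R$.
\end{definition}

The space $\cT$ is an algebra containing all the real powers of $\rho$, and $\cS$ is
an ideal of it. We give $\cS$ the seminorms $\sup|\rho^NDf|$. Elements of $\cS$, and
in particular those of $e^{-\rho}\cT$, extend smoothly by zero across $\{r=0\}$.

\subsection{Two technical results}
The first result provides an approximate solution peaking at each point near the
hypersurface. This is where~\eqref{eq:cond} is used.

\begin{proposition}\label{prop:peak}
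There is $\delta>0$ such that to each $p\in\Omega$ with $r(p)<\delta$ we can attach a
real function $f_p\in C^\infty_c(\{r>0\})$ with the following properties.\smallskip

1) We have $f_p(p)=1$, and $\frac12\rho(p)\leq\rho\leq2\rho(p)$ on
$\supp f_p$.\smallskip

2) For all integers $l,N\geq0$ we have, with constants independent of $p$,
\begin{equation}\label{eq:peak}
  \|f_p\|_{C^l}\leq C_l\,\rho(p)^{2l+1},\qquad
  \|e^{\rho}\Delta(e^{-\rho}f_p)\|_{C^l}\leq C_{lN}\,\rho(p)^{-N}.
\end{equation}
\end{proposition}

The second result will allow us to correct the errors.

\begin{definition}
A function $W\in\cT(\Omega)$ is confining if it is bounded below and there is $c>0$
such that
\begin{equation}\label{eq:confining}
  E_W(w)\geq c\int\big(|\nabla w|^2+\rho^3w^2\big),\qquad w\in C^\infty_c(\Omega).
\end{equation}
\end{definition}

\begin{proposition}\label{prop:solve}
Let $W$ be confining. There is a linear map $F\mapsto w$ from $e^{-\rho}\cS(\Omega)$
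to $C^\infty(\Omega)$ such that $(\Delta+W)w=F$. For every $\zeta\in C^\infty_c(U)$
the map $e^\rho F\mapsto\zeta e^\rho w$ is continuous from $\cS(\Omega)$ to
$\cS(\Omega)$.
\end{proposition}

These propositions are proved in Sections~\ref{sec:peak} and~\ref{sec:solve}.

\subsection{From approximate solutions to exact solutions}
We first build an approximate solution, together with a confining potential whose
support avoids its zeros.

\begin{lemma}\label{lem:random}
There are $f,W\in\cT(\Omega)$ and constants $b,c_0>0$ such that:\smallskip

(i) $\Delta(e^{-\rho}f)$ belongs to $e^{-\rho}\cS(\Omega)$;\smallskip

(ii) $W$ is nonnegative and confining;\smallskip

(iii) $|f|\geq c_0\rho^{-b}$ on $\supp W$;\smallskip

(iv) $\rho^b$ is integrable on $\Omega\setminus\supp W$.
\end{lemma}

\begin{proof}
By~\eqref{eq:peak} there is $c_1>0$ such that $f_p\geq\frac12$ on the ball of center
$p$ and radius $c_1\rho(p)^{-3}$. For $j\geq0$ choose a maximal
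$c_12^{-3j-3}$-separated subset of $\Omega\cap\{r<\delta,\ 2^j\leq\rho<2^{j+1}\}$. It
has $O(2^{3jd})$ points. Let $f_1,f_2,\ldots$ be the functions $f_p$ attached to the
points of all these subsets. Let $f_0$ be a smooth function of $r$, equal to $1$ for
$r\geq\delta$ and to $0$ for $r\leq\delta/2$. At each point of $\Omega$ at least one
$f_i$ is $\geq\frac12$. Set
\begin{equation}
  f=\sum_{i\geq0}\alpha_if_i,\qquad \alpha_i\in[-1,1].
\end{equation}
The sum is locally finite, and a point $x$ lies in the support of $O(\rho(x)^{3d})$ of
its terms. Hence~\eqref{eq:peak} shows that $f\in\cT(\Omega)$ and that (i) holds,
whatever the coefficients.

Now let the $\alpha_i$ be independent and uniformly distributed. Fix $x\in\Omega$ and
$i$ with $f_i(x)\geq\frac12$. Conditioning on the other coefficients, we see that the
event $|f(x)|\leq s$ has probability at most $2s$. Let $q$ and $C_0$ be as
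in~\eqref{eq:sobolev} for $K=\overline U$. Define $\sigma$ by
$\frac1\sigma+\frac2q=1$, and set
\begin{equation}
  b=3\sigma,\qquad B=\{x\in\Omega;\ |f(x)|\leq2c_0\rho(x)^{-b}\}.
\end{equation}
By Fubini's theorem the expectation of $\int_B\rho^b$ is at most $4c_0\mu(\Omega)$. We
can therefore fix $c_0$, and then the coefficients, so that
$(\int_B\rho^b)^{1/\sigma}\leq(2C_0)^{-1}$. H\"older's inequality
and~\eqref{eq:sobolev} then give
\begin{equation}\label{eq:bad}
  \int_B\rho^3w^2\leq\tfrac12\big(\|\nabla w\|^2+\|w\|^2\big),\qquad
  w\in C^\infty_c(\Omega).
\end{equation}

Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$.
Put $W=\rho^3\chi(\rho^bf/c_0)$. Then $W$ lies in $\cT(\Omega)$ and satisfies (iii).
It equals $\rho^3$ off $B$, which gives (iv). As $\rho\geq1$, from~\eqref{eq:bad} we
get
\[
  \int\rho^3w^2\leq\int Ww^2+\tfrac12\|\nabla w\|^2+\tfrac12\int\rho^3w^2 .
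\]
Thus $\int\rho^3w^2\leq2E_W(w)$. Since also $\|\nabla w\|^2\leq E_W(w)$, this
proves (ii).
\end{proof}

We keep $f$, $W$, $b$ and $c_0$ as in the lemma. Let $U'\Subset U$ be open and set
$\Omega'=U'\cap\Omega$. By Proposition~\ref{prop:solve} there is
$w\in e^{-\rho}\cS(\Omega')$ such that $(\Delta+W)w=-\Delta(e^{-\rho}f)$. The function
$v=e^{-\rho}f+w$ then satisfies
\begin{equation}
  \Delta v=-Ww .
\end{equation}
If $R$ is large, we have $|e^\rho w|\leq\frac12c_0\rho^{-b}$ on
$\Omega'_R:=\Omega'\cap\{\rho>R\}$, and so
\begin{equation}\label{eq:lower}
  |e^\rho v|\geq\tfrac12c_0\rho^{-b}\qquad\text{on }\Omega'_R\cap\supp W.
\end{equation}
On $\Omega_R'$ we may thus define a smooth function $V$ by setting
$V=We^\rho w/(e^\rho v)$ where $v\neq0$, and $V=0$ off $\supp W$. The numerator is in
$\cS$, while the denominator is in $\cT$ and satisfies~\eqref{eq:lower}. By the
quotient rule $V$ is in $\cS(\Omega'_R)$. We have obtained:

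\begin{proposition}\label{prop:collar}
There are $v\in e^{-\rho}\cT(\Omega')$, $R>0$ and $V\in\cS(\Omega'_R)$ such that
$(\Delta+V)v=0$ on $\Omega'_R$ and~\eqref{eq:lower} holds.
\end{proposition}

\subsection{Failure of unique continuation}
\begin{proof}[Proof of Theorem~\ref{thm:local}]
Take small neighborhoods $U'\Subset U$ of $a$, so that~\eqref{eq:cond} holds on
$\overline U$ and $\overline U\neq M$. Extend the functions $v$ and $V$ of
Proposition~\ref{prop:collar} by zero to $\{r\leq0\}$. They are smooth near $a$ and
satisfy $(\Delta+V)v=0$ there. The function $\rho^b=e^{b/r}$ is not integrable on the
intersection of $\Omega$ with any neighborhood of $a$. By Lemma~\ref{lem:random}(iv)
the set $\supp W$ accumulates at $a$, so~\eqref{eq:lower} shows that $a\in\supp v$.
This proves 1).

Let $\zeta\in C_c^\infty(U)$ be equal to $1$ near $a$ and supported in the domain of
$V$. Let $\chi\in C^\infty_c(\R)$ be equal to $1$ near $0$, and for $t>0$ put
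$V_t=\zeta\chi(r/t)V$. Then $V_t=V$ near $a$. Since $V$ is flat along $\{r=0\}$, we
have $V_t\to0$ in $C^\infty$ as $t\to0$. For small $t$, the
inequality~\eqref{eq:poincare} and the Riesz theorem provide a solution of
$(\Delta+V_t)w_t=-V_t$ on $U$ with $\|w_t\|+\|\nabla w_t\|\to0$. It is smooth, and
applying~\eqref{eq:sub2} with nested cutoffs shows that $w_t\to0$ in $C^\infty(U)$.

For small $t$ the function $h=1+\zeta w_t$ is positive and as close to $1$ as we wish.
Near $a$ it satisfies $(\Delta+V)h=0$, so for $u=v/h$ we have
\begin{equation}
  \Div_\mu(h^2\nabla u)=\Div_\mu(h\nabla v-v\nabla h)=v\Delta h-h\Delta v=0 .
\end{equation}
This is the equation $\Delta_{g,h^2\mu}u=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
If $H=TM$, then (ii)--(iv) follow from~\cite{Ar}. If $H\neq TM$, then $H$ is not
involutive, so $\cL_a\neq0$ at some point $a$. We can choose $r$ with $r(a)=0$
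satisfying~\eqref{eq:cond}, and Theorem~\ref{thm:local} shows that (ii) and (iii) fail.

Suppose in addition that $H$ is equiregular, with homogeneous dimension $D\geq4$, and
take for $\mu$ the Popp density of $g$. The Popp density of $h^{4/(D-2)}g$ is
$h^{2D/(D-2)}\mu$, so its Dirichlet form is $\int h^2|\nabla f|^2$. Its intrinsic
sublaplacian thus has the same local solutions as $\Delta_{g,h^2\mu}$, and (iv) fails.
\end{proof}

\section{Compactly supported solutions on contact manifolds}\label{sec:compact}
In this section $H$ is a contact structure, and $M$ need not be closed.

Let us first check that there are small noncharacteristic domains. In a Darboux chart
with contact form $dz+\sum(x_jdy_j-y_jdx_j)$, a small circle around the origin of the
$(x_1,y_1)$-plane is transverse to $H$. In a thin tubular neighborhood
$S^1\times B^{2n}$ of it, all the circles $S^1\times\{\mathrm{pt}\}$ are transverse to
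$H$. Hence the boundary of this neighborhood is nowhere tangent to $H$.

\begin{proposition}\label{prop:compact}
Let $\Omega$ be a noncharacteristic domain and let $\eta>0$. There are real functions
$v,V\in C^\infty(M)$ supported in $\overline\Omega$, and nonempty connected open sets
$O_\pm\Subset\Omega$, such that
\begin{equation}
  (\Delta+V)v=0,\qquad \pm v>0\ \text{ on }\overline{O}_\pm,\qquad
  |V|\leq\eta\ \text{ off }O_+\cup O_- .
\end{equation}
\end{proposition}

In particular, on every Heisenberg group $\bH^{2n+1}$ there is a real potential
$V\in C_c^\infty$ such that $\Delta+V$ annihilates a nonzero function of $C^\infty_c$.

\begin{proof}
We may assume that $\eta C_\Omega\leq1$, where $C_\Omega$ is the constant
in~\eqref{eq:poincare}. We apply Section~\ref{sec:local} with
$\Omega\Subset U'\Subset U$, so that $\Omega'=\Omega$. Let $v_1$, $R$ and $V_1$ be
given by Proposition~\ref{prop:collar}. After increasing $R$ we have
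$|V_1|\leq\eta/2$. Fix a smooth function $\vartheta:\R\to[0,1]$, equal to $0$ on
$(-\infty,1]$ and to $1$ on $[2,\infty)$, and set
\begin{equation}
  V_2=\vartheta(\rho-R)V_1,\qquad F=(\Delta+V_2)v_1 .
\end{equation}
Then $V_2\in\cS(\Omega)$ and $F\in C^\infty_c(\Omega)$. We are going to replace the
source $F$ by a measure carried by two arcs.

Let $\Omega_0\Subset\Omega$ be a nonempty connected open set containing $\supp F$. By
taking Riemann sums we write $F\mu$ as a weak limit of finite combinations of Dirac
masses at points of $\Omega_0$. Since $d\geq3$, for the $j$-th combination there are
disjoint smooth compact arcs $\gamma_j^+$ and $\gamma_j^-$ in $\Omega_0$, passing
through the positive and the negative masses respectively. Adding small multiples of
arclength, we get measures
\begin{equation}
  m_j=m_j^+-m_j^-,\qquad e_j:=m_j-F\longrightarrow0\ \text{ weakly},
\end{equation}
where $m_j^\pm$ is carried by $\gamma_j^\pm$ and dominates a positive multiple of its
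arclength.

Let $Q$ and $\cR$ be given by Lemma~\ref{lem:parametrix} for $\Delta+V_2$. We take
their kernels so close to the diagonal that all the $Qe_j$ and $\cR e_j$ are supported
in a fixed compact set $K\subset\Omega$. Then $\cR e_j\to0$ in $C^\infty$. Let
\[
  W_2=\vartheta(\rho-\max\nolimits_K\rho)\,W .
\]
This function vanishes near $K$, and $W-W_2$ is bounded. By~\eqref{eq:poincare} we
have
\[
  E_{V_2+W_2}(w)\geq\tfrac12\|\nabla w\|^2+\int W_2w^2\geq cE_W(w),\qquad
  w\in C^\infty_c(\Omega),
\]
so $V_2+W_2$ is confining. Proposition~\ref{prop:solve} therefore gives solutions of
$(\Delta+V_2+W_2)w_j=\cR e_j$ such that $e^\rho w_j\to0$ in $\cS(\Omega)$. The
distribution $v_2=v_1+Qe_j+w_j$ satisfies
\begin{equation}
  (\Delta+V_2)v_2=F+(e_j-\cR e_j)+(\cR e_j-W_2w_j)=m_j-W_2w_j .
\end{equation}

Near $\supp W_2$ we have $v_2=v_1+w_j$. Thus, for large $j$, \eqref{eq:lower} gives
$|e^\rho v_2|\geq\frac14c_0\rho^{-b}$ on $\supp W_2$. As before, $V_3=W_2w_j/v_2$
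defines an element of $\cS(\Omega)$, and $\sup|V_3|\to0$ as $j\to\infty$. Fix $j$ so
large that $|V_3|\leq\eta/2$, and write $\gamma^\pm=\gamma_j^\pm$. After extension by
zero, $v_2$ is smooth on $M\setminus(\gamma^+\cup\gamma^-)$, and there
\begin{equation}\label{eq:offarcs}
  (\Delta+V_2+V_3)v_2=0 .
\end{equation}

The difference $v_2-Qm_j$ is smooth, and $Qm_j^-$ is smooth near $\gamma^+$. Let $x$
be at a small distance $\epsilon>0$ from $\gamma^+$, and let $2L$ be the length of
$\gamma^+$. By~\eqref{eq:kernel},
\begin{equation}
  Qm_j^+(x)=\int k_Q(x,y)\,dm_j^+(y)\geq c\int_0^L\frac{ds}{\epsilon+s}-C .
\end{equation}
Hence $v_2(x)\to+\infty$ as $x$ approaches $\gamma^+$. In the same way
$v_2(x)\to-\infty$ as $x$ approaches $\gamma^-$.

Choose connected neighborhoods $O_\pm\Subset\Omega$ of $\gamma^\pm$, with disjoint
closures, such that $\pm v_2\geq1$ on $\overline O_\pm\setminus\gamma^\pm$. Let
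$\zeta_\pm\in C^\infty_c(O_\pm)$ take values in $[0,1]$ and be equal to $1$ near
$\gamma^\pm$. Define
\begin{equation}
  v=(1-\zeta_+-\zeta_-)v_2+\zeta_+-\zeta_- .
\end{equation}
This is a smooth function with $\pm v\geq1$ on $\overline O_\pm$. Set $V=-\Delta v/v$
on $O_+\cup O_-$, and $V=V_2+V_3$ off the supports of $\zeta_\pm$.
By~\eqref{eq:offarcs} the two definitions agree on the overlap, and the pair $(v,V)$
has the required properties.
\end{proof}

\section{Eigenfunctions and nodal domains}\label{sec:nodal}
In this section $M$ is closed.

\subsection{The upper bound}
\begin{proof}[Proof of Theorem~\ref{thm:courant}, part 1)]
Let $\Delta u=\lambda_ku$ and suppose that $u$ is positive on $k$ distinct nodal
domains $D_1,\ldots,D_k$. We begin as in Courant's proof. The functions
$u_i=1_{D_i}u$ are Lipschitz, and
\[
  \int|\nabla u_i|^2=\int\nabla u_i\cdot\nabla u=\lambda_k\int u_i^2 .
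\]
Some nonzero combination $w=\sum c_iu_i$ is orthogonal to the first $k-1$
eigenfunctions. Its Rayleigh quotient is $\lambda_k$, so it is an eigenfunction, and in
particular it is smooth.

Pick $i$ with $c_i\neq0$. Suppose that $du(x)\neq0$ at some $x\in\partial D_i$. Near
$x$ the zero set of $u$ is then a hypersurface. On one side $w=c_iu$. On the other side
$u<0$, and so $w=0$. This contradicts the smoothness of $w$. Hence $du=0$ on
$\partial D_i$.

It follows that the vector field $1_{D_i}\nabla u$ is Lipschitz. The derivative of a
Lipschitz map vanishes almost everywhere on its zero set, so the divergence of this
field is $-\lambda_ku_i$ almost everywhere. Integrating over $M$ gives
$\lambda_k\int u_i=0$, which is absurd as $\lambda_k>0$. Thus $u$ has at most $k-1$
positive nodal domains, and the same applies to $-u$.
\end{proof}

\subsection{Reducing the number of negative eigenvalues}
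From now on $H$ is a contact structure. We set $N=k-1$ and take
$\Omega_1,\ldots,\Omega_N$ as in Theorem~\ref{thm:eigen}.

\begin{lemma}\label{lem:index}
There is $V\in C^\infty(M)$ such that:\smallskip

(i) For $i=1,\ldots,N$ the kernel of $\Delta+V$ contains a function which is supported
in $\overline\Omega_i$ and takes both signs;\smallskip

(ii) $\Delta+V$ has at most $2N$ nonpositive eigenvalues, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $\beta\geq0$ be a nonzero smooth function supported outside
$\bigcup\overline\Omega_i$. The lowest eigenvalue of $\Delta+\beta$ is positive; call
it $2\eta$. Proposition~\ref{prop:compact}, applied to each $\Omega_i$ with this
$\eta$, gives pairs $(v_i,V_i)$ and, in all, $2N$ connected open sets
$O_1,\ldots,O_{2N}$. Put $v=\sum v_i$, $V^0=\beta+\sum V_i$ and $O=\bigcup O_l$. Then
$(\Delta+V^0)v_i=0$ for each $i$, and
\begin{equation}\label{eq:positive}
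  E_{V^0}(f)\geq\eta\|f\|^2\qquad\text{if $f$ vanishes on $O$}.
\end{equation}

Choose a smooth $\psi\geq0$ with $\{\psi>0\}=O$. Note that $v$ has no zero on
$\supp\psi=\overline O$. For $t>0$ set $a_t=(1+t\psi)^{1/2}$. Define a smooth potential
by $V^t=-\Delta(a_tv)/(a_tv)$ on $\{v\neq0\}$ and $V^t=V^0$ off $\overline O$. The
functions $a_tv_i$ lie in the kernel of $\Delta+V^t$, so (i) holds for every $t$.

On $\{v\neq0\}$ apply~\eqref{eq:ground} to the function $f/v$, first with $z=a_tv$ and
the potential $V^t$, then with $z=v$ and the potential $V^0$. The two divergence terms
differ by the divergence of a field supported in $\overline O$. Subtracting and
integrating, we get
\begin{equation}\label{eq:monotone}
  E_{V^t}(a_tf)=E_{V^0}(f)+t\int\psi v^2|\nabla(f/v)|^2 .
\end{equation}
By density this holds on the whole form domain.

Let $Z$ be the subspace of the form domain defined by the $2N$ conditions
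$\int_{O_l}fv=0$. We claim that~\eqref{eq:monotone} is positive definite on $Z$ for
large $t$. If not, there are $t_j\to\infty$ and $f_j\in Z$ with $\|f_j\|=1$ for
which~\eqref{eq:monotone} is nonpositive. Then $\|\nabla f_j\|$ is bounded, and
$\int\psi v^2|\nabla(f_j/v)|^2\to0$. A subsequence converges, weakly in the form domain
and strongly in $L^2$, to some $f\in Z$ such that
\[
  \|f\|=1,\qquad E_{V^0}(f)\leq0,\qquad \nabla(f/v)=0\ \text{ on }O.
\]
Thus $f/v$ is constant on each $O_l$, and these constants vanish because $f\in Z$. This
contradicts~\eqref{eq:positive} and proves the claim.

For large $t$ the form $E_{V^t}$ is therefore positive definite on $a_tZ$, which has
codimension $2N$. This gives (ii) for $V=V^t$.
\end{proof}

\subsection{Absorbing the potential in a conformal change}
The next lemma uses the method of sub- and supersolutions, as in the negative case of
the scalar curvature problem~\cite{KW}.

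\begin{lemma}\label{lem:conformal}
If $\Delta+V$ has a negative eigenvalue, there is a positive $h\in C^\infty(M)$ such
that, for the conformal change~\eqref{eq:conf},
\begin{equation}\label{eq:forms}
  E_V(hf)=\int f\,(\hat\Delta-1)f\,d\hat\mu,\qquad f\in C^\infty(M).
\end{equation}
\end{lemma}

\begin{proof}
Let $-\lambda<0$ be the lowest eigenvalue. The absolute value $h_0$ of a corresponding
eigenfunction also minimizes the Rayleigh quotient. So $h_0$ is an eigenfunction, and
it is smooth and positive by Proposition~\ref{prop:classical}. Consider the equation
\begin{equation}\label{eq:logistic}
  \Delta h=G(x,h),\qquad G(x,h)=-V(x)h-h^{1+2/n}.
\end{equation}
For small $\epsilon>0$ the function $\epsilon h_0$ is a subsolution, and a large
constant $A\geq\epsilon h_0$ is a supersolution. Take $C>0$ such that $G(x,h)+Ch$ is
increasing in $h\in[0,A]$. The operator $(\Delta+C)^{-1}$ preserves positivity, as one
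sees by testing against the negative part. Hence the iterates of
$h\mapsto(\Delta+C)^{-1}(G(\cdot,h)+Ch)$, starting from $\epsilon h_0$, increase to a
weak solution $h$ of~\eqref{eq:logistic} with $\epsilon h_0\leq h\leq A$.

The function $G$ is smooth for $h>0$, and the spaces $L^2_s\cap L^\infty$, $s\geq0$,
are stable under composition with smooth functions. Repeated use of
Proposition~\ref{prop:classical} then shows that $h$ is smooth. Finally,
\eqref{eq:ground} and~\eqref{eq:logistic} give
\[
  E_V(hf)=\int h^2|\nabla f|^2-\int h^{2+2/n}f^2,
\]
which is~\eqref{eq:forms}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eigen} and of Theorem~\ref{thm:courant},
part 2)]
Let $V$ be given by Lemma~\ref{lem:index}, and let $v_1,\ldots,v_N$ be the functions in
(i). If $0$ were the lowest eigenvalue of $\Delta+V$, then $|v_1|$ would be an
eigenfunction with zeros, contrary to Proposition~\ref{prop:classical}. So
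Lemma~\ref{lem:conformal} applies.

By polarization of~\eqref{eq:forms}, the functions $u_i=v_i/h$ satisfy
$\hat\Delta u_i=u_i$. Let $j\geq1$ be the number of eigenvalues of $\hat\Delta$ below
$1$, and let $j'\geq N$ be the multiplicity of $1$. By~\eqref{eq:forms} and
Lemma~\ref{lem:index}(ii) we have $j+j'\leq2N$.

The function $u=u_1+\cdots+u_N$ is an eigenfunction with eigenvalue
$\lambda_{j+1}=1$. It has at least $N$ nodal domains of each sign, and by the first
part of Theorem~\ref{thm:courant} it has at most $j$. Hence $N\leq j$, and so
$j=j'=N=k-1$. This gives the assertions on the eigenvalues and on the eigenspace. It
also shows that $u$ has exactly $N$ nodal domains of each sign. Thus each $u_i$ has two
nodal domains, and $u$ has $2k-2$.
\end{proof}

\section{Proof of Proposition~\ref{prop:peak}}\label{sec:peak}
Since $\overline U\cap\{r=0\}$ is compact, it is enough to construct $f_p$ for the
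points $p$ with $r(p)>0$ in a small neighborhood of a given point $a$ of this set. We
use the notation of Section~\ref{sub:model} near $a$.

\subsection{Reduction to the tangent group}
We take $t=r(p)^2$, and write $\kappa_p=\kappa_{p,t}$ and $P_p=t^2\kappa_p^*\Delta$. By
Taylor's formula,
\[
  r(\kappa_p(y))=r(p)+r(p)^2\ell_p(y),
\]
where $\ell_p(y)$ is smooth in $(p,y)$ and $\ell_p(0)=0$. Let
$\nu(p)=(X_jr(p))_{j\leq m}$. We have $Y_j\ell_p(0)=\nu_j(p)$ and
$\ell_a(y)=\nu(a)\cdot y'$. For $r(p)>0$ and $|y|\leq1$ we get
\begin{equation}\label{eq:weight}
  \rho\circ\kappa_p=\tau\varphi_p,\qquad \tau=\rho(p),\qquad
  \varphi_p=\exp\Big(\frac{-\ell_p}{1+r(p)\ell_p}\Big).
\end{equation}
By Lemma~\ref{lem:model}, $P_p$ and $\varphi_p$ depend smoothly on $p$ in a full
neighborhood of $a$, and $P_a$ is the model operator $\Delta^a$. For the moment we
regard $\tau$ as an independent large parameter.

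Let $\sigma_j(y,\xi)=\langle\xi,Y_j(y)\rangle$ and $\varphi_j=Y_j\varphi_p$. The
semiclassical principal symbol of $\tau^{-2}e^{\tau\varphi_p}P_pe^{-\tau\varphi_p}$ is
\begin{equation}
  q_p(y,\xi)=\sum_{j\leq m}(\sigma_j+i\varphi_j)^2 .
\end{equation}
We use the bracket
$\{f,f'\}=\partial_\xi f\cdot\partial_yf'-\partial_yf\cdot\partial_\xi f'$. Then
$\{\sigma_j,\sigma_k\}=\langle\xi,[Y_j,Y_k]\rangle$ and
$\{\sigma_j,\varphi_k\}=Y_j\varphi_k$, so that
\begin{equation}\label{eq:bracket}
  \tfrac14\{\Re q_p,\Im q_p\}=\sum_{j,k}\sigma_j\varphi_k\langle\xi,[Y_j,Y_k]\rangle
  +\sum_{j,k}(\sigma_j\sigma_k+\varphi_j\varphi_k)Y_j\varphi_k .
\end{equation}

At $y=0$ we have $\sigma_j=\xi_j$ and $\varphi_j=-\nu_j$. Writing $\xi=(\xi',\xi'')$,
we see that $q_p(0,\xi)=0$ if, and only if,
\begin{equation}\label{eq:char}
  \xi'\perp\nu(p),\qquad|\xi'|=|\nu(p)| .
\end{equation}
This puts no constraint on $\xi''$. For $p=a$ we have $\varphi_a=e^{-\nu\cdot y'}$, and
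Lemma~\ref{lem:model} gives $Y_j\varphi_k(0)=\nu_j\nu_k$. Thus,
under~\eqref{eq:char}, the formula~\eqref{eq:bracket} becomes
\begin{equation}\label{eq:levi}
  \tfrac14\{\Re q_a,\Im q_a\}(0,\xi)=|\nu|^4-\langle\xi'',\cL_a(\xi',\nu)\rangle .
\end{equation}

As $\cL_a(\nu,\nu)=0$, the condition~\eqref{eq:cond} provides $\xi'$
satisfying~\eqref{eq:char} at $a$ and such that $\cL_a(\xi',\nu)\neq0$. We then choose
$\xi''$ making~\eqref{eq:levi} negative. Keeping $\xi''$ fixed, we extend $\xi'$ to a
smooth solution of~\eqref{eq:char} for $p$ near $a$. We obtain covectors $\xi_p$ such
that
\begin{equation}\label{eq:hormander}
  q_p(0,\xi_p)=0,\qquad\{\Re q_p,\Im q_p\}(0,\xi_p)<0 .
\end{equation}

\subsection{Construction of the approximate solutions}
Under~\eqref{eq:hormander} we can use H\"ormander's construction~(\cite{Ho1},
\cite{Zw}). We go through it, because we need uniformity in $p$. Set
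\[
  \beta=\partial_\xi q_p(0,\xi_p)=2(\xi_p'-i\nu(p),0),\qquad
  \gamma=\partial_yq_p(0,\xi_p).
\]
The inequality in~\eqref{eq:hormander} means that $\Im(\bar\beta\cdot\gamma)<0$.

We first find a complex symmetric matrix $B$ with $\Im B>0$ and $B\beta=-\gamma$. The
vectors $\Re\beta$ and $\Im\beta$ are independent, so for this purpose we may assume,
after a real linear change of variables, that $\beta=(1,i,0,\ldots,0)$. For $k\geq3$
choose real entries with $B_{k1}+iB_{k2}=-\gamma_k$, and let the lower diagonal block
be $i$ times the identity. With $\beta_0=(1,i)^t$, take for the upper diagonal block
\[
  z_1I+z_2\bar\beta_0\bar\beta_0^{\,t}+\bar z_2\beta_0\beta_0^t .
\]
It maps $\beta_0$ to $z_1\beta_0+2z_2\bar\beta_0$, which equals
$-(\gamma_1,\gamma_2)^t$ for a unique pair $(z_1,z_2)$. We have
$z_1=-\frac12\bar\beta\cdot\gamma$, so the imaginary part of this block is
$(\Im z_1)I>0$. This gives $B$ at $p=a$. Since $\beta\neq0$ and positivity is an open
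condition, $B$ extends to a smooth solution for $p$ near $a$.

The operator $\beta\cdot\partial_y$ maps the homogeneous polynomials of degree $l+1$
onto those of degree $l$, with a right inverse depending smoothly on $p$. Fix $N\geq1$
and look for a polynomial phase
\[
  \Theta=\xi_p\cdot y+\tfrac12By\cdot y+\Theta_3+\cdots+\Theta_{2N},
\]
where $\Theta_l$ is homogeneous of degree $l$. The Taylor expansion of
$q_p(y,d\Theta)$ has no terms of degree $0$ or $1$. For $l\geq2$ its term of degree $l$
is $\beta\cdot\partial_y\Theta_{l+1}$ plus an expression in the preceding terms of
$\Theta$. So we can choose the $\Theta_l$ in succession to get
$q_p(y,d\Theta)=O(|y|^{2N})$. Next, we have
\begin{equation}\label{eq:wkb}
  \tau^{-2}e^{-i\tau\Theta}e^{\tau\varphi_p}P_pe^{-\tau\varphi_p}e^{i\tau\Theta}
  =q_p(y,d\Theta)+\tau^{-1}T+\tau^{-2}P_p,
\end{equation}
where $T$ is a first order operator whose principal part at $y=0$ is
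$-i\beta\cdot\partial_y$. Solving again degree by degree, we find polynomials
$A_0,\ldots,A_{N-1}$ such that $A_0(0)=1$, $A_j(0)=0$ for $j\geq1$, and
\[
  TA_0=O(|y|^{2N}),\qquad TA_j+P_pA_{j-1}=O(|y|^{2N}),\quad 1\leq j<N .
\]
All these polynomials depend smoothly on $p$ in a compact neighborhood of $a$ which
does not depend on $N$.

Choose a cutoff $\zeta_N$, independent of $p$ and equal to $1$ near $0$, on whose
support $|y|\leq1$, $\Im\Theta\geq c|y|^2$ and $\frac12\leq\varphi_p\leq2$. Put
\[
  G=\zeta_Ne^{i\tau\Theta}\sum_{j<N}\tau^{-j}A_j .
\]
We have $|y|^se^{-c\tau|y|^2}=O(\tau^{-s/2})$, and the terms containing derivatives of
$\zeta_N$ are exponentially small. Hence~\eqref{eq:wkb} gives, uniformly in $p$ and
$\tau\geq1$,
\begin{equation}
  \|G\|_{C^l}\leq C_{lN}\tau^l,\qquad
  \|e^{\tau\varphi_p}P_p(e^{-\tau\varphi_p}G)\|_{C^l}\leq C_{lN}\tau^{l+2-N}.
\end{equation}

\subsection{End of the proof}
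We now take $\tau=\rho(p)$ and set $f_{p,N}=\Re G\circ\kappa_p^{-1}$.
By~\eqref{eq:weight} this function has property 1). The map $\kappa_p^{-1}$ is affine
with linear part $O(t^{-2})$, and $t^{-2}=(\log\tau)^4=O(\tau)$. Since $\Delta$ is a
real operator, we get
\begin{equation}\label{eq:finite}
  \|f_{p,N}\|_{C^l}\leq C'_{lN}\,\rho(p)^{2l},\qquad
  \|e^\rho\Delta(e^{-\rho}f_{p,N})\|_{C^l}\leq C'_{lN}\,\rho(p)^{2l+3-N}.
\end{equation}

It remains to let $N$ grow slowly with $\rho(p)$. Choose an increasing sequence
$\Lambda_N\to\infty$ such that $\Lambda_N\geq C'_{lN}$ for all $l\leq N$. Let $N(p)$ be
the largest $N$ with $\Lambda_N\leq\rho(p)$, or $1$ if there is none, and put
$f_p=f_{p,N(p)}$. Given $l$ and $N$, the bounds~\eqref{eq:finite}
imply~\eqref{eq:peak}, with constants equal to $1$, whenever $N(p)\geq2l+4+N$. For the
other points both $\rho(p)$ and $N(p)$ are bounded, so~\eqref{eq:peak} follows
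from~\eqref{eq:finite} with larger constants. This proves
Proposition~\ref{prop:peak}.

\section{Proof of Proposition~\ref{prop:solve}}\label{sec:solve}
Since $W$ is bounded below and satisfies~\eqref{eq:confining}, the form $E_W$ is
equivalent on $C^\infty_c(\Omega)$ to $\int(|\nabla w|^2+(|W|+\rho^3)w^2)$. The
completion $\mathcal H$ of $C^\infty_c(\Omega)$ is thus a subspace of $L^2(\Omega)$,
and it is stable under multiplication by bounded Lipschitz functions. For
$F\in e^{-\rho}\cS(\Omega)$ the Riesz theorem gives a unique weak solution
$w\in\mathcal H$ of $(\Delta+W)w=F$. It satisfies $\|w\|\leq C\|F\|$, and it is smooth
on $\Omega$ by hypoellipticity.

We first prove a weighted $L^2$ bound by Agmon's method. For $N\geq0$ and $T>0$ let
$\phi=\min(\rho+N\log\rho,T)$. This function is bounded and Lipschitz. Testing the
equation against $e^{2\phi}w$ gives
\begin{equation}\label{eq:agmon}
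  E_W(e^\phi w)=\int e^{2\phi}Fw+\int|\nabla\phi|^2e^{2\phi}w^2 .
\end{equation}
Uniformly in $T$ we have $|\nabla\phi|^2\leq C_N\rho^2(\log\rho)^4$. With $c$ as
in~\eqref{eq:confining}, this is at most $\frac c2\rho^3$ when $\rho$ exceeds some
$R_N$. Hence the last term of~\eqref{eq:agmon} is at most
$\frac c2\int\rho^3e^{2\phi}w^2+C_N\|w\|^2$. Using~\eqref{eq:confining} and the
Cauchy-Schwarz inequality we get
\[
  \|\nabla(e^\phi w)\|+\|\rho^{3/2}e^\phi w\|\leq C_N\|e^\phi F\| .
\]
As $|\nabla\phi|\leq C_N\rho^{3/2}$, this also bounds $\|e^\phi\nabla w\|$. Letting
$T\to\infty$ we obtain
\begin{equation}\label{eq:L2}
  \|\rho^Ne^\rho w\|+\|\rho^Ne^\rho\nabla w\|\leq C_N\|\rho^Ne^\rho F\|,\qquad N\geq0.
\end{equation}

We turn to the higher derivatives. For $\zeta\in C^\infty_c(U)$,
$\chi\in C^\infty_c(\R)$ and an integer $j\geq1$, let $w_j=\zeta\chi(\rho-j)w$. This
function belongs to $C^\infty_c(\Omega)$. On its support $\rho-j$ is bounded, so $\rho$
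is comparable to $j$ and $e^\rho$ is comparable to $e^j$. Consider the following
statement: for all $\zeta$, $\chi$ and $N$ there is a continuous seminorm
$\mathfrak p$ on $\cS(\Omega)$ such that
\begin{equation}\label{eq:induction}
  \|w_j\|_s+\|\nabla w_j\|_s\leq j^{-N}e^{-j}\,\mathfrak p(e^\rho F),\qquad j\geq1 .
\end{equation}
It holds for $s=0$ by~\eqref{eq:L2}.

Suppose that it holds for some $s$. Let $w_j'$ be defined like $w_j$, with cutoffs
equal to $1$ near the supports of $\zeta$ and $\chi$. Writing
$\zeta_j=\zeta\chi(\rho-j)$, we have
\[
  \Delta w_j=\zeta_jF+(\Delta\zeta_j-W\zeta_j)w_j'-2\nabla\zeta_j\cdot\nabla w_j' .
\]
Each $C^l$ norm of $\zeta_j$ and of $W\zeta_j$ grows at most polynomially in $j$. Hence
$\|\Delta w_j\|_s$ obeys a bound of the form~\eqref{eq:induction} for every $N$.
By~\eqref{eq:sub2} with $K=\overline U$, the statement then holds for $s+\epsilon$.

Thus~\eqref{eq:induction} holds for all $s$. Taking $\chi=1$ on $[-1,1]$ and using the
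Sobolev embedding, we see that every seminorm of $\zeta e^\rho w$ in $\cS(\Omega)$ is
bounded by a continuous seminorm of $e^\rho F$. This proves
Proposition~\ref{prop:solve}.

\end{document}
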